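\documentclass[10pt]{amsart}

\title[Rational cubic fourfolds and K3 surfaces of bounded degree]{Rational cubic fourfolds and\\ K3 surfaces of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\allowdisplaybreaks[3]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Ch}{Ch}
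\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem*{rem*}{Remark}
\newtheorem*{warn*}{Warning}

\begin{document}
\begin{abstract}
Gu\'er\'e attached a projective K3 surface to every rational smooth complex cubic fourfold. We show that this surface can be chosen of bounded degree, and that the cubic lies on a Hassett divisor of discriminant at most $5832$. Both facts come from a new obstruction: in the stringy K\"ahler moduli space of a rational cubic, a chain of rational curves joins the Gepner point to the cusp of a K3 surface.
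\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The theory of atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} turns Iritani's blow-up formula \cite{Iritani} into birational invariants, and shows that the very general cubic fourfold is irrational. Gu\'er\'e \cite{JG} used it to prove that a rational cubic fourfold $X$ satisfies $H^4(X,\QQ)_\prim\simeq H^2(\Sigma,\QQ)(-1)$ for some projective K3 surface $\Sigma$, and he later obtained an integral version \cite{JG2}; see also \cite{Fay}. These results put no restriction on $\Sigma$. On the other hand, by the preprint \cite{OpenAI}, the very general member of the Hassett divisor $\cC_d$ \cite{Hassett} is irrational for all admissible $d$ beyond an ineffective threshold.

We prove uniform bounds that hold for every rational cubic, whatever its lattice of Hodge classes. Let $\Lambda_X$ be the Mukai lattice of $X$ \cite{AT}. It contains a lattice $A_2$ of Hodge classes whose orthogonal complement is $H^4(X,\ZZ)_\prim$, up to sign and Tate twist.

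\begin{thm*}[see Theorem \ref{main}]
There is an effectively computable constant $d_0$ such that every rational smooth complex cubic fourfold $X$ has the following properties.
\begin{enumerate}
\item There are a K3 surface $\Sigma$ with a nef and big class of degree at most $d_0$ and an integral Hodge isometry $\Lambda_X\simeq\widetilde H(\Sigma,\ZZ)$.
\item $X$ lies on a divisor $\cC_d$ with $d\le d_0$ of the form $2(a^2+ab+b^2)$.
\item $X$ lies on a divisor $\cC_d$ with $d\le 18^3=5832$.
\end{enumerate}
\end{thm*}

Item (1) contains the theorem of \cite{JG} and confines $\Sigma$ to finitely many families. Item (3) gives an explicit Zariski open set of irrational cubics. In particular, it makes the threshold of \cite{OpenAI} explicit and replaces `very general' by `general'. The discriminants in (2) are those with an associated twisted K3 surface \cite{Huy}, so the general member of $\cC_{12},\cC_{20},\cC_{30},\dotsc$ is irrational as well.

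The source of these bounds is the position of an atom in its moduli space. The Hodge classes of $\Lambda_X$ define an orthogonal modular variety $\cM_X$, the stringy K\"ahler moduli space. The plane $A_2$ gives its \textit{Gepner points}, and an associated K3 surface gives a cusp of the Baily--Borel compactification $\overline{\cM}_X$.

\begin{thm*}[see Theorem \ref{chain}]
If $X$ is rational, then a chain of rational curves in $\overline{\cM}_X$ joins a Gepner point to the cusp of an associated K3 surface.
\end{thm*}

To give an atom a period in $\cM_X$, we need quantum cohomology to be convergent, integral and positive. We call this Property $\spadesuit$ (Definition \ref{key}), and we show that it is preserved by blow-ups and blow-downs of fourfolds. Section \ref{curves} then controls the rational curves in $\overline{\cM}_X$.

\begin{rem*}
Several ingredients go back to earlier work. Compatibility of the blow-up formula with the $\hG$-integral structure is a problem of Iritani \cite[Problem 3.4]{ICM}. The Meijer function computation in Proposition \ref{gamma} is close to that of Shen--Shoemaker \cite{SS}; we also need to match it with Iritani's isomorphism. Convergence through Birkhoff factorization follows an idea of Coates--Iritani \cite{CI}. Lemma \ref{LRL} is essentially in \cite{tt}, and Proposition \ref{glue} is modelled on \cite[Theorem 9.3]{HS}. The splitting of transcendental cohomology in Section \ref{atoms} parallels \cite{OpenAI,JG2}. Section \ref{curves} uses Kudla's Green function \cite{Kudla} and the Kudla--Millson form \cite{KM}. We do not use the results of \cite{KKPY,JG,JG2,OpenAI}.
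\end{rem*}

\begin{warn*}
We do not prove a converse, and we say nothing about stable rationality. We do not expect $5832$ to be optimal. It cannot be lowered below $42$, by \cite{RS}.
\end{warn*}

\section{Quantum cohomology}
Varieties are smooth, connected and projective over $\CC$.

\subsection{Quantum connection}
Let $Y$ have dimension $n$. We write its even complex cohomology as $H(Y)=V(Y)\oplus T(Y)$, where $V(Y)$ is spanned by the rational Hodge classes and $T(Y)=V(Y)^\perp$. We set the Novikov variables to $1$ and let the parameter $\tau=\sum\tau_{2p}$ of the quantum product vary in $V(Y)$.

A \textit{chart} is a substitution $\tau=\sum_{i=1}^l\omega_i\log x_i+y$, with $\omega_i$ ample integral classes and $y\in V(Y)$. By the divisor equation, $\star_\tau$ becomes a power series in $(x,y)$. We call $Y$ \textit{convergent} if this series converges near $(0,0)$. The coefficient of $x^k$ is a Laurent polynomial of degree $O(|k|)$ in the exponentials of the coordinates of $y_2$, and a polynomial of degree $O(|k|)$ in the higher coordinates. Its suprema on two fixed balls thus differ by a factor at most $C^{|k|}$. Hence convergence does not depend on the chart, and it can be tested near any point $(0,y^\circ)$.

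With $\mu=(\deg-n)/2$ and $\Eu=c_1(Y)+\sum(1-p)\tau_{2p}$, the quantum connection is
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star_\tau~,\qquad\nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star_\tau+\mu.$$
It commutes with the Hodge group, so it preserves $V(Y)$ and $T(Y)$. Let $L=(1+O(x_1\dotsm x_l))e^{-\tau/z}$ be its standard fundamental solution in the $\tau$-direction. Let $K(Y)$ be topological $K^0$ modulo torsion, with the Hodge structure induced by the Chern character. Following \cite{Int,GGI}, we view $K(Y)$ as a lattice of flat sections through
$$s_Y(F)=(2\pi)^{-n/2}L\,z^{-\mu}z^{c_1(Y)}\,\hG_Y\Ch(F)~,\qquad\Ch=(2\pi\ci)^{\deg/2}\mathrm{ch}.$$
This lattice is invariant under the monodromies in $z$ and $x_i$. The pairing $(s(e^{-\pi\ci}z),s'(z))$ restricts on it to the Euler form $\chi$, which is unimodular. Rescaling $z$ amounts to following the \textit{Euler flow}:
$$s_Y(F)(\tau,Rz)=R^{-\mu}s_Y(F)(\tau^R,z)~,\qquad\tau^R=-c_1(Y)\log R+\sum R^{p-1}\tau_{2p}.$$

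\subsection{Stokes decomposition}
By a \textit{structure} $\cE$ we mean a TERP structure of weight zero \cite{HS}. This is a holomorphic bundle on the $z$-line with a connection having a pole of order at most two at $0$, a flat non-degenerate symmetric pairing $\cE_{-z}\times\cE_z\to\CC$, and a flat real form over $\CC^*$ on which the pairing is real. In a \textit{family} of structures, all these data are also flat in the parameter directions, where the connection has a simple pole along $z=0$. The \textit{spectrum} is the set of eigenvalues $u$ of $-z^2\nabla_{\partial_z}$ at $z=0$.

The structure is of \textit{exponential type} if its formal completion is $\bigoplus_ue^{-u/z}\otimes\mathcal R_u$ with $\mathcal R_u$ regular singular. A direction $\phi$ is \textit{regular} if the numbers $\Re(ue^{-\ci\phi})$ are distinct. Let then $S_+$ be a sector slightly larger than $\phi-\pi\le\arg z\le\phi$, and put $S_-=-S_+$. By the Hukuhara--Turrittin theorem, a formal isomorphism between connections of exponential type has a unique analytic lift on each of $S_\pm$, see \cite[\S8]{HS}. The flat sections on $S_+$ therefore split as $\bigoplus A_u$.

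Let $\cF_u(\phi)$ be the space of flat sections $s$ such that $e^{u/z}s$ has moderate growth in the direction $\phi$. For every regular direction in $S_+$, the steps of this filtration are sums of some of the $A_u$. The form $\chi$ is block triangular, because $\chi(A_u,A_{u'})=0$ when $\Re((u-u')e^{-\ci\phi})<0$.

\begin{lem}\label{stokes}
Let $K$ be a monodromy-invariant lattice of flat sections on which $\chi$ is unimodular. The following conditions are equivalent, and do not depend on the regular direction $\phi$:
\begin{itemize}
\item $K=\bigoplus_u(K\cap A_u)$,
\item each $\cF_u(\phi)$ is spanned by a sublattice of $K$ on which $\chi$ is unimodular.
\end{itemize}
\end{lem}

\begin{proof}
The space $A_u$ is the left orthogonal, inside $\cF_u(\phi)$, of the preceding step. So the second condition implies the first. The first makes the diagonal blocks of $\chi$ unimodular, so it implies the second for all regular directions in $[\phi-\pi,\phi]$. We conclude by iterating.
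\end{proof}

In this case we call the structure \textit{integral}. The lattice $\Lambda_u=K\cap A_u$ maps onto a lattice in the local system of $\mathcal R_u$ that is independent of $\phi$.

\subsection{Positivity}
For $v\in\cE_{-z}$ and $w\in\cE_z$, we set $G_z(v,w)=(\overline v,w)$.

\begin{dfn}
The structure $\cE$ is \textit{positive at radius $R$} if it has a holomorphic frame $(e_a)$ on $|z|\le R$ such that $G_z(e_a(-z),e_b(z))=\delta_{ab}$ for $|z|=R$. It is \textit{complete} if it is positive at every radius $R\le1$.
\end{dfn}

In the language of \cite{HS}, positive at radius $1$ means pure and polarized. In a trivialization, it means that $G(z)=A(-z)^\dagger A(z)$ on the unit circle, with $A$ holomorphic and invertible on the closed disc. We use the same word for any real-analytic loop with $G(z)^\dagger=G(-z)$. By Liouville's theorem, $A$ is unique up to a constant unitary matrix. Hence the frame defines a Hermitian norm $|\cdot|_R$ on the fibres over the disc, and a direct sum is positive if and only if its summands are. By the implicit function theorem in the Wiener algebra, positivity is open in the $C^1$ topology and $A$ can be chosen to depend smoothly on $G$.

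Consider a family over a disc with coordinate $\sigma$, positive at radius $1$. Since $G$ is flat, the connection along the disc has the form $D+z^{-1}\theta+z\theta^\dagger$ in the frames above, with $D$ unitary. This is a harmonic bundle. If the disc has radius $\delta$ and the eigenvalues of $\theta(\partial_\sigma)$ are bounded by $\lambda$, then Simpson's estimate \cite[Lemma 2.7]{Simpson} gives, after rescaling,
\begin{equation}\label{simpson}
|\theta(\partial_\sigma)|\le C_0(\lambda+\delta^{-1})
\end{equation}
at the centre, where $C_0$ depends only on the rank. The same holds after subtracting a holomorphic scalar from $\theta$.

\begin{lem}\label{hartogs}
Consider a family over a connected manifold that is positive at radius $1$ everywhere. If it is complete on a non-empty open set, then it is complete everywhere.
\end{lem}

\begin{proof}
Suppose first that a sequence of families over a connected curve, all positive at radius $1$, converges to a family that is positive at one point. We claim that the limit is positive everywhere. By \eqref{simpson}, the Higgs fields are locally uniformly bounded, and so are the logarithmic derivatives of the norms of flat sections over $|z|=1$. The factors $A^{\pm1}$ are bounded at the given point, hence at every point. A subsequence converges weakly in $H^\infty$ to a factorization of the limit loop, which extends across the circle by reflection.

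It is enough to prove the lemma near a closed disc $|\sigma|\le1$, assuming completeness for $|\sigma|\le r_0$. Let $I$ be the set of real $m\ge0$ such that $\cE_\sigma$ is positive at radius $|\sigma|^m$ whenever $r_0/2\le|\sigma|\le1$. It contains $0$ and is open. It is closed by the claim, applied locally on the open annulus to the pull-backs under $z\mapsto\sigma^mz$. Thus $I=[0,\infty)$, and $\cE_\sigma$ is complete for $|\sigma|<1$.
\end{proof}

Fix distinct numbers $w_j$, a regular direction for them, and sectors $S_\pm$. There is $c>0$ such that $|\Re((w_j-w_k)/z)|\ge c/|z|$ on $S_+\cap S_-$ for $j\ne k$. We say that $\cE'$ is \textit{linked} to $\cE=\bigoplus\cE_j$ if there are flat real isomorphisms $\Psi_\pm\colon\cE'\to\cE$ over $S_\pm$ such that
\begin{itemize}
\item $\Psi_\pm$ and their inverses are bounded near $0$, and $(\Psi_\mp v,\Psi_\pm w)=(v,w)$,
\item the block $B_{jk}\colon\cE_k\to\cE_j$ of $B=\Psi_+\Psi_-^{-1}-1$ vanishes unless $\Re((w_j-w_k)/z)>0$.
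\end{itemize}

\begin{pro}\label{glue}
Fix also the rank. There is $\epsilon>0$ and, for each $C>0$, there is $R_0\in(0,1)$ with the following property. Assume that $\cE'$ is linked to $\cE$, that the spectrum of $\cE_j$ is within $\epsilon$ of $w_j$, that $\cE$ and $\cE'$ are positive at all radii in $[R_0,2]$, and that $|B(z)|_1\le C$ for $|z|\le1$. Then $\cE$ is complete if and only if $\cE'$ is.
\end{pro}

\begin{proof}
\textit{Step 1.} There is $\eta>0$ such that, if $\cE$ is positive at radius $R$ and $|B(z)|_R\le\eta|z|/R$, then $\cE'$ is positive at radius $R$ and $\Psi_\pm^{\pm1}$ have norm at most $2$. The same holds with the roles exchanged and $B'=\Psi_+^{-1}\Psi_--1$.

Indeed, rescale to $R=1$ and write $J=1+B$ in the orthonormal frame. Compatibility with $G$ gives $J(z)=J(-z)^\dagger$ on the circle. So $J$ extends holomorphically to all of $S_+\cap S_-$ by $J(z)=J(-1/\bar z)^\dagger$. A cut-off in $\arg z$ gives smooth $P_\pm=1+O(\eta)$ on $S_\pm$ with $P_+=JP_-$, and the form $a=P_\pm^{-1}\bar\partial P_\pm$ is $O(\eta)$ on $\PP^1$. By the contraction principle, $\bar\partial W=-aW$ has a continuous solution $W=1+O(\eta)$. Then $Q_\pm=P_\pm W$ are holomorphic and $Q_+=JQ_-$. The matrices $Q_\mp(-1/\bar z)^\dagger Q_\pm(z)$ glue to a bounded holomorphic function. It is a constant Hermitian matrix close to $1$, which we normalize to $1$. The frames $\Psi_\pm^{-1}Q_\pm$ then glue to the required frame of $\cE'$.

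\textit{Step 2.} Fix a small $\delta>0$, and assume that $\cE$ is positive at all radii in $[e^{-\delta}R,2]$. Consider the family obtained by substituting $z=e^\sigma\zeta$. Its Higgs field on $\cE_j$ is $-w_je^{-\sigma}d\sigma$, up to an error bounded by \eqref{simpson}. For $\sigma\in[\log R,0]$ and $|\zeta|\le1$, flatness of $B_{jk}$ gives
$$\frac d{d\sigma}\log|B_{jk}(e^\sigma\zeta)|_{e^\sigma}\ge(|\zeta|^{-1}+|\zeta|)\big((c-4C_0\epsilon)e^{-\sigma}-2C_0\delta^{-1}\big).$$
Take $\epsilon=c/8C_0$ and integrate. If $R\le2R_0$ and $R_0$ is small, we obtain
\begin{equation}\label{decay}
|B(R\zeta)|_R\le C'e^{-c/(3R|\zeta|)},
\end{equation}
where $C'$ depends only on $C$ and the rank. By Step 1, if $\cE$ is complete then so is $\cE'$.

\textit{Step 3.} Let $\cE'$ be complete, and suppose that $\cE$ is positive on $(R_*,2]$ but not at some $R_*>0$. Put $R=e^{2\delta}R_*\le2R_0$. By Steps 1 and 2, $B'$ satisfies a bound of the form \eqref{decay}. By \eqref{simpson} on discs of radius $1/2$, the Higgs field of $\cE'$ is at most $C_1e^{-\sigma}$, with $C_1$ independent of $\delta$. Hence, from radius $R$ to radius $R_*$, the norm of $B'$ grows at most by the factor $\exp(16\delta C_1/(R|\zeta|))$. We choose $\delta\le c/96C_1$, and then $R_0$ small. Step 1 now applies at radius $R_*$ and shows that $\cE$ is positive there, a contradiction.
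\end{proof}

\subsection{Invariant property}
From now on, positivity and completeness of a quantum connection refer to its summand $V(Y)$. For a real ample class $\omega$, let $G^Y_\omega$ be the loop defined by the Poincar\'e pairing and the real forms $e^{\omega/z}z^{-\mu}(2\pi\ci)^{\deg/2}V(Y)_\RR$.

\begin{lem}\label{LRL}
The loop $G^Y_\omega$ is positive. In any chart, the quantum connection of a convergent variety is positive at radius $1$ for $y$ bounded and $x$ small. Moreover, with $a=-\sum\log|x_i|$, the norms $v\mapsto|a^\mu v|_1$ are uniformly equivalent to a fixed norm.
\end{lem}

\begin{proof}
By the Lefschetz decomposition and the Hodge--Riemann relations, $G^Y_\omega$ is a sum of symmetric powers of the loop of a curve with $\int\omega=1$. In the basis $(1,\omega)$, this loop is $\left(\begin{smallmatrix}2&-z\\1/z&0\end{smallmatrix}\right)$, and $(1,z+2\omega)/\sqrt2$ is an orthonormal frame.

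Write $\sum\omega_i\log|x_i|=-a\omega$, where $\omega$ stays in a compact set of ample classes. We have $L=(1+O(e^{-a}))e^{-\tau/z}$, and the imaginary part of $\tau_2$ in the last factor does not affect the real form. The map $a^\mu$ is a real isometry, and $a^{-\mu}\alpha a^\mu=a^{-p}\alpha$ for $\alpha\in H^{2p}$. Hence the loop $G(a^\mu\cdot,a^\mu\cdot)$ approaches $G^Y_\omega$ times the positive scalar loop $e^{\tau_0/z-\bar\tau_0z}$.
\end{proof}

Let $\cU(Y)\subset V(Y)$ be the union of all chart domains $\{0<|x_i|<\epsilon,\ \|y\|<C\}$ on which the product converges and is positive at radius $1$. It is connected, since any two ample classes lie in the open cone of a common chart. Let $\cU^\circ(Y)$ be the connected dense open subset where the spectrum has maximal cardinality.

\begin{dfn}\label{key}
The variety $Y$ satisfies \textit{Property $\spadesuit$} if it is convergent and, on some non-empty open subset of $\cU^\circ(Y)$, its quantum connection is of exponential type, integral and complete.
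\end{dfn}

The three conditions then hold on all of $\cU^\circ(Y)$. Completeness even holds on $\cU(Y)$, by Lemma \ref{hartogs}. Over $\cU^\circ(Y)$, the formal completion splits holomorphically into blocks indexed by the spectrum. Regularity of a twisted block is an analytic condition on $\tau$, by the G\'erard--Levelt criterion, so it holds everywhere. The family is then isomonodromic: the $\mathcal R_u$ and the $A_u$ are locally constant, and the formal solutions depend holomorphically on $\tau$ \cite[Chapter II]{SabbahBook}. Hence integrality propagates too.

\begin{exa}\label{Pn}
Projective space satisfies Property $\spadesuit$. It is convergent by \cite{Conv}. For $\tau\in H^2$, the spectrum is simple and the $A_u$ are spanned by the members of a full exceptional collection \cite{GGI}. For such $\tau$, the connection is also positive at every radius: by \cite{Int} it is the structure of a tame Laurent polynomial, which is pure and polarized by \cite[\S4]{Sabbah}. At nearby parameters, it is linked to a sum of quantum connections of points, with $B$ uniformly bounded. It is therefore complete by Proposition \ref{glue}.
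\end{exa}

\section{Birational transformation}
Let $\imath\colon Z\hookrightarrow Y$ have codimension $r\ge2$ and normal bundle $\cN$. Let $\pr\colon\tY\to Y$ be the blow-up, $\jmath\colon E\hookrightarrow\tY$ the exceptional divisor, and $\pi\colon E\to Z$ its projection. We put $p=-[E]$ and fix an ample integral class $\omega$ on $Y$. Its pull-backs are also denoted by $\omega$.

\subsection{Blow-up formula}
We consider the quantum connection of $\tY$ at the parameter $\omega\log x+p\log q+y$, and write $t=(x,y)$ and $\nu_j=(e^{-\pi\ci(2j+1)}q)^{1/(r-1)}$. The following is \cite[Theorem 5.18]{Iritani}, restricted to Hodge parameters by \cite{Notes}. We have absorbed the Novikov variables into the parameters.

\begin{thm}[Iritani]\label{Bl}
There are a formal invertible change of variables $y\mapsto(\tau(t),\varsigma_0(t),\dotsc,\varsigma_{r-2}(t))$ and a formal isomorphism $\Psi=(\Psi_Y,\Psi_0,\dotsc,\Psi_{r-2})$ from the quantum connection of $\tY$ to the sum of those of $Y$ at $\omega\log x+\tau(t)$ and of $Z$ at $\omega\log x+\varsigma_j(t)$. The map $\Psi$ is a power series in $t$ with coefficients in $\CC[z](\!(q^{-1/2(r-1)})\!)$. It is homogeneous, flat in $(t,q,z)$, equivariant for the Hodge group, and it preserves the pairings. At $t=0$, it commutes with the divisor classes of $Y$, and
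\begin{align*}
\tau&=O(q^{-1}),&\varsigma_j&=(r-1)\nu_j-c_1(\cN)\log\nu_j+O(\nu_j^{-1}),\\
\Psi_Y&=\pr_*+O(q^{-1}),&\Psi_j(\jmath_*\pi^*\alpha)&=\ci(r-1)^{-1/2}\nu_j^{1-r/2}\big(\alpha+O(\nu_j^{-1})\big).
\end{align*}
\end{thm}

By homogeneity we may set $q=1$, and $\Psi$ becomes a power series in $(t,z)$. Denote its source by $\cE'(t)$ and its target by $\cE(t)$. At $t=0$, the summands of $\cE(0)$ are regular singular up to the exponential factors given by $0$ and the $(r-1)\nu_j$. Hence $\Psi^\circ=\Psi(0)$ has lifts $\Psi^\circ_\pm$. The lattices of flat sections still make sense at $t=0$, once the factor $x^{-\omega/z}$ is removed.

\subsection{Integral structure}
\begin{pro}\label{gamma}
The lifts $\Psi^\circ_\pm$ map $K(\tY)$ onto $K(Y)\oplus K(Z)^{r-1}$.
\end{pro}

\begin{proof}
By homogeneity, we may fix $z=1$ and let $q\to\infty$ instead. At $x=0$, only the multiples $k\ell$ of a line $\ell$ in a fibre of $\pi$ contribute. The two-pointed moduli space maps to $E\times_ZE$. This map is birational for $k=1$, and for $k>1$ the virtual dimension exceeds the dimension of the target. Hence
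\begin{equation}\label{extremal}
p\star\alpha=p\alpha+q\,\jmath_*\pi^*\pi_*\jmath^*\alpha.
\end{equation}
A flat section $s$ is determined by $g=\pr_*s$ and the $f_l=\pi_*(p^l\jmath^*s)$ for $0\le l\le r-2$. With $\partial=q\partial_q$, Equation \eqref{extremal} gives
$$\partial g=\imath_*f_0~,\qquad\partial f_l=-f_{l+1}+q\,\pi_*(p^{l+1})f_0.$$
Let $\delta_i$ be the Chern roots of $\cN$. From $\prod(p+\delta_i)=0$ on $E$, we get $f_l=(-\partial)^lf_0$ for $l\le r-2$ and $\prod_i(\delta_i-\partial)f_0=\partial(qf_0)$.

Take $s=s_{\tY}(F)$. Write $\Ch(\jmath^*F)=c_F(p)$, where $c_F(\sigma)$ is a Laurent polynomial in $e^{2\pi\ci\sigma}$ over $H(Z)$, and set
$$\Phi(\sigma)=(2\pi)^{-n/2}\,\hG_Z\,q^{-\sigma}\,\Gamma(1-\sigma)\prod_i\Gamma(\sigma+\delta_i)\,c_F(\sigma).$$
Then, for some constant $g_\infty$, we have
$$f_0=\sum_{k\ge0}\Res_{\sigma=-k}\Phi~,\qquad g=g_\infty-\imath_*\sum_{k\ge0}\Res_{\sigma=-k}\frac\Phi\sigma.$$
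Indeed, these series solve the equations. The first one has the right leading term as $q\to0$, since $\pi_*h(p)=\Res_{\sigma=0}h(\sigma)/\prod(\sigma+\delta_i)$. We find $g_\infty$ by comparing leading terms too.

First, let $F=\pr^*F'$. The blow-up formula for characteristic classes \cite[\S15.4]{Fulton} reads
$$\hG_{\tY}=\pr^*\hG_Y\cdot\Gamma(1-p)\prod_i\frac{\Gamma(1+p+\delta_i)}{\Gamma(1+\delta_i)},$$
where a multiple $p\alpha$ of $p$ stands for $-\jmath_*\alpha$. It gives $g_\infty=(2\pi)^{-n/2}\hG_Y\Ch(F')$. The sums of residues are integrals along $\Re\sigma=1/2$, which converge for $|\arg q|<(r+1)\pi/2$. They are $O(q^{-1/2})$, and so are their $\partial$-derivatives. Thus $s$ is bounded in this sector and $\pr_*s\to g_\infty$. By Theorem \ref{Bl}, the $Y$-component of the image of $s$ is $s_Y(F')$.

Second, let $F=\jmath_*(\pi^*F'\otimes\cO(j))$. Then $c_F=\Ch(F')e^{2\pi\ci j\sigma}(1-e^{2\pi\ci\sigma})$, and Riemann--Roch gives $g_\infty=0$. By the reflection formula,
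$$\Phi=-2\pi\ci\,(2\pi)^{-n/2}\,\hG_Z\Ch(F')\,\nu_j^{-(r-1)\sigma}\,\frac{\prod_i\Gamma(\sigma+\delta_i)}{\Gamma(\sigma)}.$$
The sums of residues are now Meijer $G$-functions. Their asymptotics as $\nu_j\to+\infty$ \cite[\S5.7]{Luke} show that $s$ decays like $e^{-(r-1)\nu_j}$, and that
$$f_0=-\ci(r-1)^{-1/2}\nu_j^{1-r/2}\big(1+O(\nu_j^{-1})\big)\,s_Z(F'),$$
with $s_Z(F')$ taken at the parameter $\varsigma_j$. Since $(f_0,\alpha)=(s,\jmath_*\pi^*\alpha)$ and $\Psi$ preserves the pairings, Theorem \ref{Bl} shows that the image of $s$ is $-s_Z(F')$ in the $j$-th copy. The section $s$ lies in the smallest step of the filtration for directions near $\arg\nu_j=0$. It thus belongs to the corresponding $A_u$ on the two adjacent half-planes, and keeps its asymptotics for $|\arg\nu_j|<\pi$. All this holds for any $j\in\ZZ$, because changing $j$ by $r-1$ changes the sections $s_Z(F')$ only by a sign and a twist by $\det\cN$.

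By Orlov's theorem, $K(\tY)$ is a semiorthogonal sum of $\pr^*K(Y)$ and the $r-1$ copies of $K(Z)$ with $1-r<2j+1\le r-1$. For small $\arg q>0$, all the asymptotics above hold together. In such a direction, each $\cF_u$ is spanned by some of Orlov's summands, and the graded lattices are $K(Y)$ and $K(Z)$. We conclude by Lemma \ref{stokes}.
\end{proof}

\subsection{Convergence}
In the $t$-direction, $\cE$ and $\cE'$ have a logarithmic pole along $x=0$ with nilpotent residue $\omega/z$. Hence they are obtained from the constant families $\cE(0)$ and $\cE'(0)$, with connection $d+z^{-1}\omega\,dx/x$, by unique gauge transformations $M$ and $M'$ that equal $1$ at $t=0$. These equal $1$ at $z=\infty$ and preserve the pairings. Their coefficients of $t^\alpha$ are polynomials of degree $O(|\alpha|)$ in $z^{-1}$. By uniqueness,
\begin{equation}\label{birk}
\Psi M'=M\Psi^\circ.
\end{equation}

\begin{pro}\label{conv}
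The variety $\tY$ is convergent if and only if $Y$ and $Z$ are. In that case the change of variables converges, and for small $t$ the maps $\Psi_\pm(t)=M\Psi^\circ_\pm M'^{-1}$ link $\cE'(t)$ to $\cE(t)$. They have a common asymptotic expansion, and $B=\Psi_+\Psi_-^{-1}-1$ is bounded uniformly in $t$ for $|z|\le1$.
\end{pro}

\begin{proof}
For large $k$, the class $k\omega+c_1(\tY)$ is ample. The Euler flow relates its chart to the variables $t$ by a monomial substitution, under which total degrees stay comparable. So $\tY$ is convergent if and only if $\cE'(t)$ converges.

Assume that $Y$ and $Z$ are convergent, and use $x,\tau,\varsigma_j$ as coordinates. Then $M$ is holomorphic for small $t$ and $z\ne0$. The equation in $z$ gives $|M^{\pm1}|\le Ce^{C/|z|}$. The coefficient of $z^{-k}$ vanishes to order at least $k/C$ at $t=0$. By the Schwarz lemma, for every $\epsilon>0$ we thus have $|M^{\pm1}|\le Ce^{\epsilon/|z|}$ for $t$ small enough.

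The lifts $\Psi^\circ_\pm$ differ by $O(e^{-c/|z|})$ for some $c>0$. Interpolate them by a smooth $P$ with $\bar\partial P=O(e^{-c/|z|})$. Let $\rho$ be a cut-off function with small support, equal to $1$ near $z=0$, and put
$$\Phi=P^{-1}(1+\rho(M-1))P~,\qquad a=\bar\partial\Phi\cdot\Phi^{-1}.$$
Near $0$ we have $a=P^{-1}(MbM^{-1}-b)P$ with $b=\bar\partial P\cdot P^{-1}$. Hence $a$ is bounded, compactly supported, holomorphic in $t$ and zero at $t=0$. For small $t$, the equation $\bar\partial W=-Wa$ has a continuous solution close to $1$, holomorphic in $t$, with $W(\infty)=1$. Then $M''=W\Phi$ is holomorphic on $\PP^1\setminus\{0\}$, and
$$M\Psi^\circ_\pm M''^{-1}=M(\Psi^\circ_\pm P^{-1})M^{-1}\cdot PW^{-1}$$
is bounded near $0$, with bounded inverse. These two maps differ by an exponentially small term, so they have a common asymptotic expansion by the Ramis--Sibuya theorem. Expanding in $t$ gives a second Birkhoff factorization of the form \eqref{birk}. Hence $M'=M''$, and $M'$ converges. The coefficient of $z^{-1}$ in $M'(1)$ is $-y$, so the change of variables converges, and $\tY$ is convergent.

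The converse is the same argument with $M$ and $M'$ exchanged, $\Psi^\circ$ inverted, and $(x,y)$ as coordinates. Finally, $B=MB(0)M^{-1}$ with $M$ block diagonal, and $\Psi_\pm(t)$ are real by Proposition \ref{gamma}. So they link the two structures.
\end{proof}

\subsection{Positivity}
\begin{lem}\label{middle}
Assume that $\tY$ is convergent, and put $t_a=(e^{-a},0)$. For each small $\delta>0$ and each $R_0>0$, the structure $\cE'(t_a)$ is positive at all radii in $[R_0,e^{\delta a}]$ once $a$ is large.
\end{lem}

\begin{proof}
Take a sequence $a\to\infty$ and radii $e^b$ in this range. It suffices to prove positivity along a subsequence. By the Euler flow, we work at radius $1$ and at the parameter $-a\omega-bc_1$, where $c_1=c_1(\tY)$. Put $q=e^{-(r-1)b}$. For small $\delta$, the real form on the unit circle is the image of $V(\tY)_\RR$ under
$$\big(1+O(e^{-a/2})\big)\,L^\circ\,e^{(a\omega+bc_1)/z}z^{-\mu}z^{c_1}\,\hG_{\tY}\,(2\pi\ci)^{\deg/2}.$$
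Here $L^\circ q^{-p/z}$ is the fundamental solution attached to \eqref{extremal}, with $L^\circ=1+O(q)$.

Let $\mathsf w$ be the grading of $V(\tY)$ given by $\mu_Y$ on $\pr^*V(Y)$ and by $\mu_Z$ on each $\jmath_*(p^l\pi^*V(Z))$, for $0\le l\le r-2$. By hard Lefschetz on $Y$ and $Z$, it splits the weight filtration of $\omega$. This filtration is preserved by $L^\circ$ and by cup products, since they commute with $\omega$. Rescaling by $\lambda^{\mathsf w}$ with $\lambda\to\infty$ replaces these operators, and the pairing, by their graded parts. We describe those on
$$V(Y)\oplus\big(V(Z)\otimes H(\PP^{r-2})\big).$$
On the first summand, $L^\circ$, $z^{c_1}$ and $\hG_{\tY}$ become the identity. On the second, $c_1$ becomes $(r-1)p$, and \eqref{extremal} becomes the quantum multiplication of $\PP^{r-2}$ with parameter $-q$. The class $\hG_{\tY}$ becomes $\Gamma(1+p)^{r-1}\pi p/\sin(\pi p)$, whose last factor preserves the real form. The pairing on the second summand becomes minus the product pairing. In the loop $G$, this sign is cancelled by the extra factor $2\pi\ci$ coming from the degree shift of $\jmath_*$.

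If $b$ converges, we take $\lambda=a$. The loops tend to $G^Y_\omega\oplus(G^Z_\omega\otimes G')$, where $G'$ is the loop of the small quantum connection of $\PP^{r-2}$. This is positive by Lemma \ref{LRL} and Example \ref{Pn}.

If $b\to\infty$, we first rescale by $b^\mu$. The exponent becomes $((a/b)\omega+c_1)/z$, while $L^\circ$, $z^{c_1}$ and $\hG_{\tY}$ tend to $1$ and still preserve the filtration. If $a/b$ has a finite limit $\kappa\ge1/\delta$, then $\kappa\omega+c_1$ is ample and the loops tend to $G^{\tY}_{\kappa\omega+c_1}$. Otherwise we rescale again with $\lambda=a/b$, and the limit is $G^Y_\omega\oplus(G^Z_\omega\otimes G^{\PP^{r-2}}_{(r-1)p})$. Both limits are positive, and positivity is open.
\end{proof}

\begin{thm}\label{equiv}
The variety $\tY$ satisfies Property $\spadesuit$ if and only if $Y$ and $Z$ do. In that case, for small generic $t$, the spectrum of $\tY$ is the disjoint union of those of $Y$ and of the $r-1$ copies of $Z$. The map $\Psi_+(t)$ identifies the corresponding lattices $\Lambda_u$, with their Euler forms and Hodge structures.
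\end{thm}

\begin{proof}
By Proposition \ref{conv}, we may assume that the three varieties are convergent. The structures $\cE(t)$ and $\cE'(t)$ are formally isomorphic, so one is of exponential type if the other is. Then $\Psi_+(t)$ is the sectorial lift of this formal isomorphism, so it matches the spaces $A_u$ and their pairings. It is Hodge equivariant by uniqueness, and it matches the lattices by Proposition \ref{gamma}. This settles integrality and the last two assertions.

For completeness, we bound $|B(t_a)|_1$ independently of $a$. By Lemma \ref{LRL}, we must bound $a^{-\mu}B(t_a)a^\mu$, where $\mu$ is the sum of the gradings of $Y$ and of the copies of $Z$. We have $B(t_a)=B(0)+O(e^{-a})$. The map $B(0)$ commutes with $\omega$, by uniqueness of the lifts. So it does not decrease $\mu$, by hard Lefschetz, and the bound follows.

Proposition \ref{glue} now provides a radius $R_0$. We fix a small rational $\delta$ and a large $a$. By Lemmas \ref{LRL} and \ref{middle}, the proposition applies to all $t$ near $t_a$, and $\cE'(t)$ is positive at all radii in $[1,e^{\delta a}]$. Thus $\cE(t)$ is complete if and only if the image of $\cE'(t)$ under the Euler flow with $R=e^{\delta a}$ is complete. These images fill an open subset of $\cU(\tY)$, because $\omega+\delta c_1(\tY)$ is ample. The parameters of the summands of $\cE(t)$ fill open subsets of $\cU(Y)$ and $\cU(Z)$. This proves both implications.
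\end{proof}

\section{Examples regarding Property $\spadesuit$}
\subsection{Low dimension}
\begin{pro}\label{two}
Every variety of dimension at most two satisfies Property $\spadesuit$.
\end{pro}

\begin{proof}
Suppose first that $K_Y$ is nef. The genus-zero invariants of non-zero degree vanish, since either there is no rational curve or the unpointed virtual dimension is negative. So the spectrum is $\{\tau_0\}$, and the connection is of exponential type and integral. We have $\hG_Y=\exp(-\gamma c_1+\zeta(2)\mathrm{ch}_2)$, where $\gamma$ is Euler's constant. Hence the real form on the unit circle is $e^{-(\tau_0+\tau_4)/z}$ times that of $G^Y_\omega$, with $\omega=-\Re\tau_2+\gamma K_Y$. The Euler flow with $R\le1$ adds a nef class to $\omega$ and shrinks $\tau_4$. This proves completeness for points and curves. For a surface, the primitive classes split off as a positive summand. On the span of $1,\omega,\omega^2$, the loop depends, up to rescaling and a positive scalar loop, only on $\int\tau_4/\int\omega^2$. It is positive when this ratio is small, and the ratio decreases in modulus along the flow.

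By Example \ref{Pn} and Theorem \ref{equiv}, it remains to treat one ruled surface over each curve $C$. Embed $C$ in a smooth surface $S\subset\PP^3\subset\PP^4$ of degree at least $5$. Blow up $C$ in $\PP^4$, and then the strict transform of $S$, which is isomorphic to $S$. The result satisfies Property $\spadesuit$. It is the blow-up of the product of the two ideals, so it is also the blow-up of $\mathrm{Bl}_S\PP^4$ along the preimage of $C$. That preimage is a ruled surface over $C$, and it satisfies Property $\spadesuit$ by Theorem \ref{equiv}.
\end{proof}

By weak factorization \cite{AKMW}, we deduce the following.

\begin{cor}\label{four}
Property $\spadesuit$ is a birational invariant of fourfolds. It holds for every rational fourfold.
\end{cor}

\subsection{Atoms of K3 type}\label{atoms}
Let $\Lambda$ be an even unimodular lattice of signature $(4,20)$ with a Hodge structure whose lattice $N$ of Hodge classes has signature $(2,\rho)$, with $\rho\le20$. Let $\Gamma$ be the group of isometries of $N$ acting trivially on $N^\vee/N$. Equivalently, $\Gamma$ consists of the isometries of $\Lambda$ that fix $N^\perp$ pointwise. We set
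$$\cD=\{[\varpi]\in\PP(N_\CC)~|~(\varpi,\varpi)=0,~(\varpi,\overline\varpi)>0\}~,\qquad\cM=\Gamma\backslash\cD,$$
and write $\overline\cM$ for the Baily--Borel compactification.

Assume that $Y$ satisfies Property $\spadesuit$ and that $T(Y)$ lies in the middle degree. The second condition holds for surfaces and for unirational fourfolds. Let $U$ be the restriction of $\Eu\star$ to $T(Y)$. Since $\mu=0$ there, flatness gives $\partial_\alpha U=\alpha\star$, which commutes with $U$. Hence the generalized eigenspaces $T_u$ of $U$ are constant, and its eigenvalues $u$ are single-valued holomorphic functions on every chart. We call these eigenvalues the \textit{atoms} of $Y$. For an atom $u$, the lattices $\Lambda_u$ form a local system, whose monodromy is trivial on the transcendental part $K(Y)\cap T_u$.

\begin{dfn}\label{K3type}
An atom $u$ is \textit{of K3 type} if $(\Lambda_u,-\chi)$ is a lattice $\Lambda$ as above and the following holds on a non-empty open subset of $\cU^\circ(Y)$. For each $s\in A_u$, the limit of $ze^{u/z}s$ as $z\to0$ exists, and it vanishes exactly when $s$ is orthogonal to a certain point $\varpi(\tau)\in\cD$, called the \textit{period}.
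\end{dfn}

\begin{lem}\label{period}
The condition of Definition \ref{K3type} then holds on all of $\cU^\circ(Y)$, and the period is holomorphic.
\end{lem}

\begin{proof}
Since $\chi$ is symmetric on $A_u$, the monodromy of $\mathcal R_u$ is trivial. So the sections $e^{u/z}s$ have Laurent expansions in $z$, holomorphic in $\tau$. By analytic continuation, their poles are at most simple and the residue map has rank at most one. The residue map is never zero. Otherwise these sections, whose Gram matrix is invertible, would form a frame of the formal block. Then $V(Y)$ would act by scalars on the generalized eigenspace of $u$ in $V(Y)$, which is a direct factor of this algebra of dimension at least two.

Hence $\varpi$ is a holomorphic family of isotropic lines in $N_\CC$. By a theorem of Mochizuki \cite[\S9]{Mochizuki}, a complete structure of exponential type is mixed in the sense of \cite[Definition 9.1]{HS}. That is, each $\mathcal R_u$ carries a polarized mixed Hodge structure, whose weight filtration is the monodromy filtration and whose Hodge filtration is given by the orders at $z=0$. Here the monodromy is trivial, so $\CC\varpi\subset\varpi^\perp\subset N_\CC$ is a pure Hodge structure. Thus $(\varpi,\overline\varpi)$ never vanishes, and it stays positive.
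\end{proof}

An \textit{arc} is a germ $\tau(\epsilon)=\omega\log\epsilon+h(\epsilon)$, with $\omega$ ample integral and $h$ holomorphic at $0$, that lies in $\cU^\circ(Y)$ for small $\epsilon\ne0$. Two points of $\overline\cM$ are \textit{chained} if they are equal or joined by a connected finite union of rational curves.

\begin{pro}\label{class}
Let $u$ be an atom of K3 type. Its period has a limit in $\overline\cM$ along every arc, and any two such limits are chained. The bijection between the atoms of $\tY$ and those of $Y$ and $Z$, given by Theorem \ref{equiv}, preserves the K3 type and the chain class of these limits.
\end{pro}

\begin{proof}
The period does not depend on $\tau_0$ and is invariant under the Euler flow. Given two arcs, choose a chart in which the $\omega_i$ form a basis and both ample classes lie in their open cone. Replace $\epsilon$ by a high power, apply the Euler flow with $R=\epsilon$, discard $\tau_0$, and take a power of $\epsilon$ again. After absorbing $h_2$ into $x$, the arcs become holomorphic germs $\gamma_1,\gamma_2$ through the origin of the chart.

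Pull the period map back by $(\epsilon_1,\epsilon_2)\mapsto\gamma_1(\epsilon_1)+\gamma_2(\epsilon_2)$. We obtain a locally liftable holomorphic map to $\cM$ on the complement of a curve germ in a bidisc. After blowing up points, this curve has normal crossings. By Borel's theorem \cite{Borel}, applied on local ramified covers, the map then extends to a holomorphic map to $\overline\cM$. The fibre over the origin is a point or a tree of projective lines, and it meets both axes. This proves the first assertion.

For the second, take $t=\epsilon^kt_0$ in Theorem \ref{equiv}, with $k$ large and $t_0$ generic. This gives arcs for $Y$ and $Z$. After the Euler flow with $R=\epsilon^{-1}$, it also gives an arc for $\tY$, with ample class $k\omega+c_1(\tY)$. The map $\Psi_+(t)$ has an invertible limit at $z=0$, so it identifies the conditions of Definition \ref{K3type} and the periods.
\end{proof}

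\begin{exa}\label{K3}
A projective K3 surface $\Sigma$ has a single atom, with $\Lambda=\widetilde H(\Sigma,\ZZ)$. Here $L=e^{-\tau/z}$, so the atom is of K3 type with period $\exp(\tau_2/2\pi\ci)$. Along any arc, the period tends to the cusp defined by the class of a point. We call it the \textit{cusp of $\Sigma$}.
\end{exa}

\subsection{Cubic fourfolds}
For a cubic fourfold $X$, we write $\cM_X$ for the space $\cM$ attached to $\Lambda_X$. Its Gepner points are the images of the two isotropic lines of $A_2\otimes\CC$.

\begin{pro}\label{cubic}
Every smooth cubic fourfold $X$ satisfies Property $\spadesuit$. It has a single atom, which is of K3 type with lattice $\Lambda_X$. Along the arc $\tau=h\log\epsilon$, where $h$ is the hyperplane class, the period is a Gepner point.
\end{pro}

\begin{proof}
Let $X_0$ be a general cubic containing two disjoint planes. The blow-up of $X_0$ along the planes is the blow-up of $\PP^2\times\PP^2$ along a K3 surface, cut out by equations of bidegrees $(1,2)$ and $(2,1)$. So $X_0$ satisfies Property $\spadesuit$. By Theorem \ref{equiv} and Proposition \ref{class}, its generic spectrum has $9+1-6=4$ elements, and it has a single atom, which is of K3 type.

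Identify $H(X)$ with $H(X_0)$ by parallel transport. The monodromy group is Zariski dense in the orthogonal group of $H^4_\prim$ \cite{Beauville}, so this orthogonal group preserves the Gromov--Witten invariants. The potential thus depends on the primitive part $\tau'$ of $\tau$ only through $(\tau',\tau')$, and $X$ is convergent because $X_0$ is.

For $\tau\in V(X)$, let $\Pi$ be the span of $\Re\tau'$ and $\Im\tau'$. The primitive Hodge classes of $X_0$ span a positive definite space of dimension at least two. So a real isometry of $H^4_\prim$ carries $\Pi$ into $V(X_0)$. It identifies the connection of $X$ at $\tau$, with its real form, with a connection of $X_0$. By symmetry, $H^4_\prim\cap\Pi^\perp$ is a direct summand on which $\Eu\star$ is a scalar. Its intersection with $V(X)$ is positive definite, hence complete. The complementary summand is a summand of $V(X_0)$, hence complete too.

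At $\tau=h\log\epsilon$, the spectrum consists of $0$ and three other eigenvalues, and $\Eu\star$ vanishes on $H^4_\prim$ \cite{Givental}. So these points lie in $\cU^\circ(X)$. Integrality at them is invariant under deformation. It follows that $X$ satisfies Property $\spadesuit$, and that its only atom is of K3 type, with period in the sum of $\Pi_\CC$ and the ambient cohomology.

At the same points, $\Lambda_u$ contains $K(X)\cap H^4_\prim=H^4(X,\ZZ)_\prim$, see \cite[\S2]{AT}. The orthogonal complement of this sublattice is even and positive definite, of rank $2$ and determinant $3$, so it is $A_2$. Hence $\Lambda_u\simeq\Lambda_X$. Since $\Pi=0$, the period lies in $A_2\otimes\CC$.
\end{proof}

\begin{thm}\label{chain}
Let $X$ be a rational smooth cubic fourfold. There are a projective K3 surface $\Sigma$ and a Hodge isometry $\Lambda_X\simeq\widetilde H(\Sigma,\ZZ)$ for which a Gepner point and the cusp of $\Sigma$ are chained in $\overline\cM_X$.
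\end{thm}

\begin{proof}
We follow the atom of $X$ along a weak factorization from $X$ to $\PP^4$ with connected centres, using Proposition \ref{class}. Since $\PP^4$ has no atom, at some blow-down it becomes an atom of the centre. This centre is a surface with $p_g>0$. Contracting $(-1)$-curves, we reach the atom of its minimal model $\Sigma$, whose lattice is all of $K(\Sigma)$. The Euler form of $\Sigma$ is therefore symmetric, so $K_\Sigma$ is numerically trivial. As $K(\Sigma)$ has rank $24$, the surface $\Sigma$ is a K3 surface. We conclude by Proposition \ref{cubic} and Example \ref{K3}.
\end{proof}

\section{Rational curves in the moduli space}\label{curves}
We keep $N$, $\Gamma$ and $\cM$ as in Section \ref{atoms}. A point $\varpi\in\cD$ splits each $v\in N_\RR$ as $v_++v_-$, with $v_+$ in the positive plane of $\varpi$. We put $h_v=(v_+,v_+)$ and $\|v\|^2=2h_v-(v,v)$. This is the Hodge norm.

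\subsection{Gaussian sums}
For a Euclidean lattice $L$ and $t>0$, let $\vartheta_L(t)=\sum_{v\in L}e^{-\pi t\|v\|^2}$. By Poisson summation, the corresponding sum over a translate of $L$ is at most $\vartheta_L(t)$. For a primitive sublattice $P$, give $L/P$ the quotient metric. Then
\begin{align}
\vartheta_L(t)&\le\vartheta_P(t)\,\vartheta_{L/P}(t),\label{upper}\\
\vartheta_L(t)&\ge\frac{t^{-\rk L/2}}{\covol L}\,\vartheta_{L^\vee\cap P^\perp}(1/t)=\frac{t^{-\rk P/2}}{\covol P}\,\vartheta_{L/P}(t).\label{lower}
\end{align}

\begin{lem}\label{line}
Assume that $\rk L\le20$, that the non-zero vectors of $L$ have length at least $m$, and that $tm^2\ge108$. Then $\vartheta_L(t)\le1+10^{-9}$, and for each non-zero $v\in L$ we have
$$\int_0^1\sum_{l\in L}e^{-\pi t\|l+sv\|^2}ds\le\frac1{m\sqrt t}+10^{-9}.$$
\end{lem}

\begin{proof}
A translate of $L$ has at most one point of length less than $m/2$, and at most $(k+2)^{20}$ points of length less than $(k+1)m/2$. So its points of length greater than $m/4$ contribute at most
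$$e^{-27\pi/4}+\sum_{k\ge1}(k+2)^{20}e^{-27\pi k^2}<10^{-9}.$$
We may take $v$ primitive. It remains to consider the classes $l\in L/\ZZ v$ at a distance $\delta\le m/4$ from the line $\RR v$. Such a class contributes $e^{-\pi t\delta^2}/(\|v\|\sqrt t)$ to the integral. The open ball of radius $m/2$ about $l$ cuts on the line a chord of length $m(1-4\delta^2/m^2)^{1/2}\ge me^{-\pi t\delta^2}$. These chords are disjoint, so their lengths add up to at most $\|v\|$.
\end{proof}

\subsection{Green function}
Let $C$ be the normalization of an irreducible curve in $\overline\cM$ that meets $\cM$. Let $\tC$ be the normalization of an irreducible component of its preimage in $\cD$. For $x\in C$ over $\cM$, let $e_x$ be the ramification index of $\tC\to C$. At the other points, the \textit{cusps} of $C$, put $e_x=\infty$.

With $dd^c=\frac\ci{2\pi}\partial\bar\partial$, set $\Omega=-dd^c\log(\varpi,\overline\varpi)$. The metric $2\pi\Omega$ has curvature at most $-1$ on $\tC$. So the Ahlfors--Schwarz lemma gives
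\begin{equation}\label{arakelov}
\int_C\Omega\le2g(C)-2+\sum_x\Big(1-\frac1{e_x}\Big).
\end{equation}

Let $N_0\subset N$ and $N_0'\subset N^\vee$ consist of the vectors orthogonal to $\varpi$ all along $\tC$. They are negative definite. We fix $0<t<1/2$ and write
$$c=t^{-\rk N/2}|\det N|^{-1/2}~,\qquad\vartheta_0=\vartheta_{N_0}(t)~,\qquad\vartheta_0'=c\,\vartheta_{N_0'}(1/t).$$
Using Kudla's function $\xi_t(v)=e^{\pi t(v,v)}\int_t^\infty e^{-2\pi sh_v}\,ds/s$, we define a non-negative function on $C$ minus its cusps by
$$\Xi=\sum_{v\in N\setminus N_0}\xi_t(v)+c\sum_{v\in N^\vee\setminus N_0'}\xi_{1/t}(v).$$
For $x\in C$ with local coordinate $w$, let $\kappa_x=\liminf_{w\to0}\Xi/\log|w|^{-2}$.

\begin{lem}\label{mass}
We have $\sum_x\kappa_x\le(\vartheta_0+\vartheta_0')\int_C\Omega$.
\end{lem}

\begin{proof}
We first check that the series converges in $L^1_{\mathrm{loc}}(\tC)$. On a finite cover of $C$, the variation $N_\CC$ is a sum of irreducible complex variations tensored with constant Hodge structures \cite[Proposition 1.13]{Deligne}. An irreducible subvariation with at least two Hodge types contains $\varpi$ or $\overline\varpi$. So it equals the span of all the values of $\varpi$, or the conjugate of this span. Such a subvariation exists because $\varpi$ is not constant. Hence the values of $\varpi$ and $\overline\varpi$ span a sum of isotypic components, which is defined over $\overline\QQ$. By Liouville's inequality, the supremum of $h_v$ on a fixed disc is at least a negative power of $2+\|v\|$, for $v\in N^\vee\setminus N_0'$. The functions $(v,\varpi)$ lie in a finite-dimensional space, so the $L^1$ norm of $\log h_v$ on the disc is $O(\log(2+\|v\|))$. The convergence follows from $\xi_t(v)\le e^{-\pi t\|v\|^2}\log(1+1/(2\pi th_v))$.

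The current $dd^c\log h_v$ is the sum of $\Omega$ and the divisor of $(v,\varpi)$. Therefore
$$dd^c\xi_t(v)\le\varphi_t(v):=(2\pi t\,b(v)-1)\,e^{-\pi t\|v\|^2}\,\Omega.$$
Here $b(v)=2|(v,\varpi')|^2/\|\varpi'\|^2$, where $\varpi'$ is the component of the derivative of $\varpi$ orthogonal to the positive plane. The quadratic form $b$ has trace $2$, so $\varphi_1$ is an eigenfunction of the Fourier transform with eigenvalue $-1$. Poisson summation gives $\sum_N\varphi_t+c\sum_{N^\vee}\varphi_{1/t}=0$. Since $b$ vanishes on $N_0'$, we obtain $dd^c\Xi\le(\vartheta_0+\vartheta_0')\Omega$.

As $\Xi\ge0$ and $\Omega$ has finite mass, this inequality extends across the cusps. Thus $(\vartheta_0+\vartheta_0')\Omega-dd^c\Xi$ is a positive measure on $C$, with mass at least $\kappa_x$ at each point $x$.
\end{proof}

\subsection{Elliptic points and cusps}
Let $x\in C$ satisfy $e_x>1$, and let $\gamma\in\Gamma$ be a local monodromy of $\tC$ at $x$. Its semisimple part $\gamma_s$ has a finite order $e$, and $e\ge e_x$ unless $x$ is a cusp. We set
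$$P=N\cap(\gamma-1)N_\QQ~,\qquad\eta=\frac{\vartheta_0}{\vartheta_{N_0\cap P}(t)}\ge1~,\qquad\lambda=\prod_{\zeta'\ne1}\big(t|1-\zeta'|\big)^{-1/2},$$
where $\zeta'$ runs over the eigenvalues of $\gamma$, with multiplicities.

If $x$ is not a cusp, then $\gamma$ fixes the period $\varpi_x$ at a point above $x$. At a cusp, write $w=e^{2\pi\ci\sigma}$, $y=\Im\sigma$ and $\gamma=\gamma_s\exp\nu$, with $\nu\ne0$ nilpotent. Schmid's orbit theorems \cite{Schmid}, applied to $N_0^\perp$, give the following.
\begin{itemize}
\item We have $\varpi=e^{\sigma\nu}\psi$, where $\psi$ is holomorphic in $w^{1/e}$ and $\psi(0)$ is an eigenvector of $\gamma_s$.
\item There are real isometries, fixing $N_0$ and commuting with $\gamma_s$, that conjugate $\nu$ to $\nu/y$ and carry $\varpi(\sigma)$ to points converging to some $\varpi_x\in\cD$ as $y\to\infty$.
\item The point $\varpi_x$ is the base point of an $\mathrm{SL}_2$-orbit with nilpotent element $\nu$. The submodule $N_1\subset N_\RR$ generated by its positive plane is either twice the standard representation or its symmetric square. The complement $N_1^\perp$ is trivial and negative definite.
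\end{itemize}
In both cases, let $\zeta$ be the eigenvalue of $\gamma_s$ on $\varpi_x$. At a cusp it is also the eigenvalue on $\psi(0)$, and $\gamma_s$ has eigenvalues $\zeta^{\pm1}$ on $N_1$.

\begin{lem}\label{local}
If $x$ is a cusp with $\zeta=1$, then $\kappa_x\ge\lambda\eta/2\pi t$. In all other cases, we have $e\kappa_x\ge\lambda\eta-\max(\vartheta_0,\vartheta_0')$.
\end{lem}

\begin{proof}
Since $\gamma$ acts trivially on $N^\vee/N$, the map $\gamma-1$ embeds $N^\vee/(N^\vee\cap P^\perp)=P^\vee$ into $P$. Hence, for any Hodge norm,
\begin{equation}\label{covol}
(\covol P)^2\le\text{the product of the non-zero singular values of }\gamma-1.
\end{equation}
Moreover, for any sublattice $L\subset N$ containing $P$ and $N_0$, the map $N_0/(N_0\cap P)\to L/P$ is injective and does not increase lengths. So $\vartheta_{L/P}(t)\ge\eta$ by \eqref{upper}. Finally, if $v$ is negative and $h_v\to0$, then $\xi_t(v)$ is asymptotic to $-e^{\pi t(v,v)}\log h_v$.

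Assume that $x$ is not a cusp and that $\zeta=1$. Then $P$ lies in $L=N\cap\varpi_x^\perp$, and $\gamma$ preserves the Hodge norm. By \eqref{lower} and \eqref{covol}, we have $\vartheta_L(t)\ge\lambda\eta$. Each $v\in L$ satisfies $h_v=O(|w|^{2/e})$, so $e\kappa_x\ge\vartheta_L(t)-\vartheta_0$.

Assume that $\zeta\ne1$. Then $\varpi_x\in P_\CC$, the fixed space $P^\perp$ is negative definite, and $\gamma-1$ is invertible on $P_\RR$. By \eqref{lower} and \eqref{covol} at $\varpi_x$, we have $c\,\vartheta_{N^\vee\cap P^\perp}(1/t)\ge\lambda\eta$. Each $v\in P^\perp$ is orthogonal to $\varpi_x$, and to $\psi(0)$ at a cusp. So $h_v=O(|w|^{2/e})$ again, and $e\kappa_x\ge\lambda\eta-\vartheta_0'$.

Assume that $x$ is a cusp and that $\zeta=1$. Let $\Theta(\alpha)$ be the sum $\vartheta_N(t)$ computed with the squared norm $\alpha\|v_+\|^2+\|v_-\|^2$. A change of variable in each integral, and Poisson summation in the second sum, give
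$$\Xi=\int_1^\infty\big(\Theta(\alpha)-\vartheta_0\big)\frac{d\alpha}{1+\alpha}+\int_0^1\Big(\Theta(\alpha)-\frac{\vartheta_0'}\alpha\Big)\frac{d\alpha}{1+\alpha},$$
with non-negative integrands. The space $P_\RR$ is the sum of the plane $\mathrm{im}\,\nu$ and of $\mathrm{im}(\gamma_s-1)\subset N_1^\perp$. At $\varpi_x$ there are two possibilities.
\begin{itemize}
\item The singular values of $\nu$ are $1,1$, and $\mathrm{im}\,\nu$ is isotropic. The new norm multiplies its areas by $(1+\alpha)/2$.
\item The singular values are $\sqrt2,\sqrt2$, and $\mathrm{im}\,\nu$ is spanned by a vector of the positive plane and an isotropic vector orthogonal to it. Areas are multiplied by $(\alpha(1+\alpha)/2)^{1/2}$.
\end{itemize}
By \eqref{lower} and \eqref{covol}, we obtain $\Theta(\alpha)\ge(1+o(1))\lambda\eta\,y\,f(\alpha)/t$ locally uniformly in $\alpha$, where $f(\alpha)$ is $2/(1+\alpha)$ or $(\alpha(1+\alpha))^{-1/2}$. In both cases $\int_0^\infty f(\alpha)\,d\alpha/(1+\alpha)=2$. The claim follows from $\log|w|^{-2}=4\pi y$.
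\end{proof}

\begin{pro}\label{rational}
Assume that $C$ is rational.
\begin{enumerate}
\item For $t=1/18$, we have $\vartheta_0>1+10^{-9}$ or $\vartheta_0'>0.9999$.
\item There is an effective absolute constant $t_0>0$ such that $\vartheta_0'>1$ for $t=t_0$.
\end{enumerate}
\end{pro}

\begin{proof}
Suppose that the conclusion fails. We show that $\kappa_x\ge(\vartheta_0+\vartheta_0')(1-1/e_x)$ for all $x$. Lemma \ref{mass} then gives $\sum(1-1/e_x)\le\int_C\Omega$, which contradicts \eqref{arakelov}.

(1) A cyclotomic factor $\Phi_k$ of the characteristic polynomial of $\gamma$, with $k\ge2$, contributes the factor $18^{\deg\Phi_k/2}\Phi_k(1)^{-1/2}$ to $\lambda$. This is at least $2k-1$: it equals $18$ for $k=6$, and otherwise it is at least $3^{\deg\Phi_k}\ge2k-1$. Hence $\lambda\ge2e-1$. Note that $\vartheta_0+\vartheta_0'<2-10^{-5}$. If $x$ is not a cusp, Lemma \ref{local} gives
$$e\kappa_x\ge2(e-1)-10^{-9}\ge(\vartheta_0+\vartheta_0')(e-1).$$
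At a cusp with $\zeta\ne1$, some cyclotomic factor is repeated, so $\lambda\ge3(2e-1)$ and $\kappa_x\ge2$. At a cusp with $\zeta=1$, we have $\kappa_x\ge9/\pi>2$.

(2) Here $\vartheta_0'\le1\le\vartheta_0$. Let $k$ be the number of eigenvalues of $\gamma$ other than $1$, so that $\lambda\ge(2t)^{-k/2}$. Let $j=\rk(N_0\cap P)$. The non-zero vectors of this lattice have length at least $1$, so $\vartheta_{N_0\cap P}(t)\le C_1t^{-j/2}$ for an absolute constant $C_1$. At a cusp with $\zeta=1$, we have $j\le k$, since $P$ has negative index $k$. In the other cases $\rk P=k$ and $j<k$, since $\gamma$ acts non-trivially on $\tC$. The order $e$ is bounded, because $\rk N\le22$. By Lemma \ref{local}, we get $\kappa_x\ge2\vartheta_0$ in all cases once $t$ is small enough.
\end{proof}

Let $W\subset N$ be a primitive sublattice with positive index $2$ and no non-zero isotropic vector. By Meyer's theorem, $\rk W\le4$. The image $\cM_W$ of $\cD\cap\PP(W_\CC)$ in $\cM$ is compact. We regard $N/W$ as a Euclidean lattice, by projection to $W^\perp$ and a change of sign.

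\begin{cor}\label{short}
Assume that a rational curve in $\overline\cM$ meets $\cM_W$ and is not contained in it. Then the minimal length $m$ of a non-zero vector of $N/W$ is at most an effective absolute constant $m_0$. If $W=A_2$, then $3m^2<5834$.
\end{cor}

\begin{proof}
Choose $\tC$ through a point of $\PP(W_\CC)$, and use the Hodge norm at this point. Since $\tC$ is not contained in $\PP(W_\CC)$, some $v\in N\setminus W$ is orthogonal to $N_0'$. Assume that $tm^2\ge108$. By Poisson summation and Lemma \ref{line} for $N/W$, we have
$$\vartheta_0'\le c\,\vartheta_{N^\vee\cap v^\perp}(1/t)=\int_0^1\sum_{l\in N}e^{-\pi t\|l+sv\|^2}ds\le\vartheta_W(t)\Big(\frac1{m\sqrt t}+\varepsilon\Big).$$
Here $\varepsilon\le10^{-9}$ is the tail estimated in the proof of that lemma, and it tends to $0$ effectively as $tm^2\to\infty$. Each non-zero $l\in W$ satisfies $\|l\|^2\ge|(l,l)|\ge2$, so $\vartheta_W(t_0)$ is bounded by an absolute constant. Proposition \ref{rational}(2) therefore bounds $m$.

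Let $W=A_2$ and $t=1/18$, and suppose that $3m^2\ge5834$. Then $tm^2>108$. The lattice $N_0$ embeds isometrically in $N/W$, so $\vartheta_0\le1+10^{-9}$. We have $\vartheta_{A_2}(1/18)=6\sqrt3\,\vartheta_{A_2^\vee}(18)\le6\sqrt3\,(1+10^{-15})$. Hence
$$\vartheta_0'\le\sqrt{5832/5834}+10^{-7}<0.9999,$$
which contradicts Proposition \ref{rational}(1).
\end{proof}

\section{Rational cubic fourfolds}
Let $N\subset\Lambda_X$ be the lattice of Hodge classes of a cubic fourfold $X$. Both $\Lambda_X/A_2$ and $H^4(X,\ZZ)/\ZZ h^2$ are the dual of the primitive lattice. So $X$ lies on $\cC_d$ if and only if $N/A_2$ has a primitive vector of squared length $d/3$. Equivalently, $A_2$ lies in a primitive sublattice $W\subset N$ of rank $3$ with $|\det W|=d$, and then $d$ is even. Since $W_\QQ\simeq(A_2)_\QQ\oplus\langle-d/3\rangle$, the lattice $W$ is isotropic exactly when $d=2(a^2+ab+b^2)$ for some integers $a,b$.

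\begin{lem}\label{degree}
Assume that $N$ contains a hyperbolic plane and an isotropic lattice $W$ as above. Then $\Lambda_X\simeq\widetilde H(\Sigma,\ZZ)$ for a K3 surface $\Sigma$ with a nef and big class of degree at most $d$.
\end{lem}

\begin{proof}
Let $f\in W$ be primitive and isotropic. Write $(f,N)=\delta\ZZ$ and $W\cap f^\perp=\ZZ f\oplus\ZZ g$. Then $0<\delta^2(g,g)\le d$.

Let $e_1,e_2$ be the standard basis of the hyperbolic plane. The vectors $e_2$ and $e_1+v-\frac12(v,v)e_2$, for $v$ orthogonal to the plane, generate $N$. They are isotropic and pair with $N$ onto $\ZZ$. So for each prime $p\mid\delta$, one of them, say $v_p$, is such that $(v_p,f)/\delta$ is prime to $p$. By the Chinese remainder theorem, there is $v\in N$ with $(v,f)=\delta$ that is $p$-adically close to $\delta v_p/(v_p,f)$ for all these $p$. We may thus assume that $2\delta^2$ divides $(v,v)$. Put
$$e=v-\frac{(v,v)}{2\delta}f.$$
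This vector is isotropic, and satisfies $(e,f)=\delta$ and $e\equiv v$ modulo $\delta N$. Hence $(e,N)=\ZZ$, and $e$ lies in a hyperbolic plane of $N$.

By the surjectivity of the period map, there are a K3 surface $\Sigma$ and a Hodge isometry $\Lambda_X\simeq\widetilde H(\Sigma,\ZZ)$ sending $e$ to the class of a point. The vector $\delta g-(e,g)f$ is orthogonal to $e$, so it defines a divisor class of square $\delta^2(g,g)$ on $\Sigma$. Up to sign and reflections, this class is nef and big.
\end{proof}

\begin{thm}\label{main}
There is an effectively computable constant $d_0$ such that every rational smooth cubic fourfold $X$ has the following properties.
\begin{enumerate}
\item There are a K3 surface $\Sigma$ with a nef and big class of degree at most $d_0$ and a Hodge isometry $\Lambda_X\simeq\widetilde H(\Sigma,\ZZ)$.
\item $X$ lies on a divisor $\cC_d$ with $d\le d_0$ of the form $2(a^2+ab+b^2)$.
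\item $X$ lies on a divisor $\cC_d$ with $d\le5832$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{chain}, a chain of rational curves joins a Gepner point to the boundary of $\overline\cM_X$. Let $W\supset A_2$ be primitive and anisotropic. The compact set $\cM_W$ contains the Gepner points, so some curve of the chain meets it without being contained in it. Corollary \ref{short} with $W=A_2$ now gives (3), because discriminants are even.

In general, Corollary \ref{short} provides a primitive sublattice $W'\supset W$ with $\rk W'=\rk W+1$ and $|\det W'|\le m_0^2|\det W|$. Starting from $A_2$, we reach an isotropic lattice $W$ with $|\det W|\le3m_0^6$ in at most three steps. The orthogonal complement of $A_2$ in $W$ is definite, of bounded rank and determinant. So the pair $A_2\subset W$ belongs to a finite computable list. Choose a non-zero isotropic vector $f$ for each pair in the list. The saturation of $A_2+\ZZ f$ is an isotropic lattice of rank $3$, whose discriminant is at most a constant $d_0$. This proves (2).

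Finally, $N$ contains a hyperbolic plane by Theorem \ref{chain}, so (1) follows from Lemma \ref{degree}.
\end{proof}

\end{document}
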